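\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\boldsymbol X}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\hth}{\hat{\boldsymbol\theta}}
\newcommand{\tth}{\tilde{\boldsymbol\theta}}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bone}{\boldsymbol 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\sP}{\mathsf P}
\newcommand{\Red}{\mathsf{Red}}
\newcommand{\Ov}{\mathsf{Ov}}
\newcommand{\poly}{\mathrm{poly}(K)}
\newcommand{\Var}{\mathrm{Var}}

\title{The Computational Cost of Continuous Latents in Tabular Data}
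\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A table can be compressed by estimating latent variables for its rows and columns and coding the entries given these estimates. We ask whether this can be done both optimally and efficiently when the latents are continuous. We consider $n\times n$ binary tables whose entry probabilities are a monotone, or an $\alpha$-H\"older, function of the latents. The overhead of a code, in bits, is governed by the squared error with which it estimates these probabilities.

For monotone tables the optimal error is $n$ up to logarithms. We prove that every polynomial of degree $n^{c}$ has error at least $n^{1+c}$, for an absolute constant $c>0$. This answers negatively, for low-degree algorithms, the question of whether the minimax rate for permuted bivariate isotonic matrices and stochastically transitive tournaments is efficiently attainable.

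For H\"older tables we prove a low-degree lower bound and give a polynomial-time code with the same exponent, for every $\alpha$. The exponent is $2/(1+\alpha)$ for $\alpha\le 1/3$, it is $3/2$ for $1/3\le\alpha\le 1/2$, and it is $(2\alpha+2)/(2\alpha+1)$ for $\alpha\ge 1/2$. It exceeds the information-theoretic exponent exactly when $\alpha>1/3$.
\end{abstract}

\section{Introduction}

For stationary ergodic sequences, efficiency and optimality go together: Lempel--Ziv coding is fast and attains the entropy rate. Montanari and Weiner \cite{MW23} showed that sequence compressors can miss the entropy rate of a table. They proposed to estimate a latent variable for each row and column, and to code the entries given the estimates. They proved this to be asymptotically optimal when the latents take finitely many values and can be recovered, and they left continuous latents as an open direction.

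The objective of this paper is to determine what continuous latents cost. We consider a table $\bX\in\{0,1\}^{n\times n}$ in which $X_{ij}=1$ with probability $\theta_{ij}=Q(u_i,v_j)$. The latents $u_i,v_j\in[0,1]$ and the kernel $Q$ are unknown. The number of bits lost by not knowing $\bth=(\theta_{ij})$ is governed by the squared error $\|\hth-\bth\|_F^2$ of the fitted probabilities (Lemma \ref{lem:codes}). We treat the two standard nonparametric assumptions on $Q$.
\begin{enumerate}
\item \emph{Monotone kernels.} Here estimating the latents means sorting the rows and columns. Exhaustive search achieves overhead $O(n\log^2n)$. We prove that estimators of degree $n^c$ incur $n^{1+c}$ (Theorem \ref{thm:mono}). This is our main result.
\item \emph{H\"older kernels of order $\alpha$.} Exhaustive search achieves the exponent $\max\{2/(1+\alpha),1\}$. We prove a low-degree lower bound (Theorem \ref{thm:smooth}) and a polynomial-time upper bound (Theorem \ref{thm:alg}) with the common exponent
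\begin{equation}\label{eq:gamma}
\gamma(\alpha):=\begin{cases}2/(1+\alpha)&\text{if }\alpha\le 1/3,\\ 3/2&\text{if }1/3\le\alpha\le 1/2,\\ (2\alpha+2)/(2\alpha+1)&\text{if }\alpha\ge 1/2.\end{cases}
\end{equation}
\end{enumerate}

The lower bounds are unconditional statements about polynomials. Low-degree polynomials are a standard proxy for efficient algorithms in noisy problems \cite{SW22,Wei25}, but a bound against them is evidence, not proof, of hardness for all polynomial-time algorithms. The constant $c$ is very small, and we do not determine the exact exponent in the monotone case.

Section \ref{sec:impl} describes the efficient codes and Section \ref{sec:model} the model. Section \ref{sec:theory} states the results, and Section \ref{sec:disc} discusses extensions.

\subsection{Related work}

Monotone tables are known in statistics as bivariate isotonic matrices with unknown permutations. They arise in ranking and crowdsourcing. Shah, Balakrishnan, Guntuboyina and Wainwright \cite{SBGW17} showed that the minimax squared error is $n$ up to logarithms, and that singular value thresholding \cite{Cha15} gives $n^{3/2}$. They asked whether the minimax rate can be reached in polynomial time. The efficient rate was later lowered to $n^{5/4}$ \cite{MPW20} and then to $n^{7/6+o(1)}$ \cite{LM20,PCV24}, in models where entries may be sampled repeatedly.

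The evidence on a gap has been mixed. The planted clique bound of \cite{SBW19} concerns adaptation to simple matrices and does not affect the worst-case rate. Level sets can be estimated optimally in polynomial time \cite{GCV24}. To our knowledge, Theorem \ref{thm:mono} is the first lower bound for a general class of efficient estimators that separates them from the worst-case minimax rate.

H\"older tables are the bipartite version of smooth graphons, whose minimax rate was found by Gao, Lu and Zhou \cite{GLZ15}. The best efficient rate known to us is that of singular value thresholding, $n^{(2\alpha+2)/(2\alpha+1)}$ \cite{Xu18}. Luo and Gao \cite{LG24} proved a low-degree lower bound of order $n^{(2\alpha+3)/(2\alpha+2)}$ for $\alpha>1/2$, which does not match it. We show that the spectral exponent is optimal for $\alpha\ge1/2$, and we improve on it for $\alpha<1/2$.

Several of our tools are borrowed. The cumulant bound is due to Schramm and Wein \cite{SW22}. Conditioning cumulants on the latents follows \cite{EGV25}, where block models with random means are treated. Hiding a direction by matching moments is familiar from statistical query lower bounds \cite{DKS17}, and we use Prouhet's partition of the integers \cite{Wri59}. Lemma \ref{lem:codes} is the resolvability argument of Barron and Cover \cite{BC91}. Averaging over estimated neighbours goes back at least to \cite{ZLZ17}. The main new step is to match moments inside the class of monotone kernels.

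\subsection{Notations}

We write $[k]=\{1,\dots,k\}$, and $\|\cdot\|$ is the Frobenius norm. Code lengths are in bits. The letter $C$ denotes constants that may change from line to line. They are absolute for monotone kernels, and may depend on $\alpha$ for H\"older kernels. To \emph{clip} a matrix is to project its entries on $[1/4,3/4]$. For a matrix $\bth$ of probabilities, $\sP_{\bth}$ is the corresponding product law on tables.

\section{Implementation}\label{sec:impl}

\subsection{Base compressor}

The encoder computes a matrix $\hth$ with a short description, rounds its parameters to $O(\log n)$ bits each, and clips it. It writes the description in a header. It then applies arithmetic coding to the entries, with probabilities $\hat\theta_{ij}$.

\subsection{Latent estimation}

\paragraph{Spectral estimation ($\alpha\ge 1/2$).} Let $k=\lceil n^{1/(2\alpha+1)}\rceil$. Take for $\hth$ the best approximation of $\bX$ of rank $\lceil\alpha\rceil k$, described by its two factors.

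\paragraph{Matching-based estimation ($\alpha<1/2$).} Let $k=\lceil n^{1/(1+\alpha)}\rceil$ and $h=\lfloor n/(8k)\rfloor$. Split the rows and the columns into halves. For each of the four quadrants $I\times J$:
\begin{enumerate}
\item Among doubly stochastic $I\times I$ matrices $S$ with zero diagonal and entries at most $1/h$, maximize
\begin{equation}\label{eq:LP}
\sum_{i,i'\in I}S_{ii'}\sum_{j\notin J}X_{ij}X_{i'j}.
\end{equation}
\item Compute a $J\times J$ matrix $S'$ in the same way, from the entries in $I^c\times J$.
\item Set $\tth_{IJ}=S\bX_{IJ}S'^{\sf T}$.
\end{enumerate}
Then cluster the rows of $\tth$ into $k$ classes with a constant-factor approximation algorithm for $k$-means \cite{JV01}, and likewise the columns. Take for $\hth$ the matrix of block averages of $\tth$, described by the labels and the $k^2$ averages.

The result is a block code like that of \cite{MW23}, with a different clustering step. Distances between rows are hard to estimate directly, because the noise variances are unknown. In the linear program \eqref{eq:LP} the unknown row norms cancel.

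\section{A probabilistic model}\label{sec:model}

The latents $u_1,\dots,u_n,v_1,\dots,v_n$ are independent and uniform on $[0,1]$. Given a kernel $Q:[0,1]^2\to[1/4,3/4]$, the entries are conditionally independent, with
\[
\mathbb P(X_{ij}=1\mid \boldsymbol u,\boldsymbol v)=\theta_{ij}:=Q(u_i,v_j).
\]
The class $\cM$ consists of the kernels that are nondecreasing in each argument. The class $\cS_\alpha$ consists of the kernels whose partial derivatives of order at most $\lceil\alpha\rceil-1$ are bounded by $1$, and whose derivatives of order $\lceil\alpha\rceil-1$ are H\"older with exponent $\alpha-\lceil\alpha\rceil+1$ and constant $1$.

A \emph{plug-in code} writes a prefix-free header of $\ell(\bX)$ bits, and then arithmetic-codes the entries in a fixed order. The probability $\hat\theta_{ij}$ used for entry $(i,j)$ may depend on the header and on the earlier entries. This covers sequential predictors, low-rank codes, and the frequency-based scheme of \cite{MW23}. The redundancy and the overhead of the code are
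\[
\Red(Q):=\E[\text{code length}]-n^2H(X_{11}\mid u_1,v_1),\qquad \Ov(Q):=\Red(Q)+\E\,\ell(\bX).
\]
The overhead counts the header twice. For a code without a header the two quantities agree.

An \emph{estimator of degree $D$} is an $n\times n$ matrix $f(\bX)$ of real polynomials of degree at most $D$ in the entries of $\bX$. A plug-in code \emph{has degree $D$} on a class of kernels if some such $f$ satisfies $\E\|\hth-f(\bX)\|^2\le n$ for all $Q$ in the class. The slack allows for rounding and clipping.

\begin{example}
A context model that predicts each entry from at most $D$ adaptively chosen earlier entries has degree $D$. So does any average of such models.
\end{example}

\section{Theoretical analysis}\label{sec:theory}

We first describe what is possible without computational constraints. We then state the lower bounds, and finally analyze the codes of Section \ref{sec:impl}. Proofs are in Appendices \ref{app:fact}--\ref{app:alg}.

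\subsection{Ideal compression}

\begin{lemma}\label{lem:codes}
$(a)$ Every plug-in code satisfies $\E\|\hth-\bth\|^2\le\Ov(Q)$.

$(b)$ Suppose that the header is the index of $\hth$ in a fixed finite set $\Theta$ of clipped matrices. Then $\Ov(Q)\le C\big(1+\log|\Theta|+\E\|\hth-\bth\|^2\big)$.
\end{lemma}

\begin{proposition}\label{prop:ideal}
There are plug-in codes with
\[
\sup_{Q\in\cM}\Ov(Q)\le Cn\log^2n,\qquad \sup_{Q\in\cS_\alpha}\Ov(Q)\le C\big(n^{2/(1+\alpha)}+n\big)\log n.
\]
\end{proposition}

This restates the upper bounds of \cite{SBGW17,GLZ15} in terms of bits. It also shows that the entropy $H(\bX)$ is within these amounts of $n^2H(X_{11}\mid u_1,v_1)$.

\subsection{Failure of low-degree schemes}

\subsubsection{Monotone tables}

\begin{theorem}\label{thm:mono}
There are absolute constants $c>0$ and $n_0$ such that, for $n\ge n_0$, every estimator $f$ of degree at most $n^c$ satisfies
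\[
\sup_{Q\in\cM}\E\|f(\bX)-\bth\|^2\ge n^{1+c}.
\]
The same holds if $f$ takes as input up to $n^c$ tables that are conditionally independent given the same latents.
\end{theorem}

\begin{remark}
Here is the idea of the construction. Rows and columns fall into $K$ groups, where $K$ is a small power of $n$, and a staircase background separates the groups. A fraction $p\approx n^{-1/2}$ of each group is exceptional. A random fraction $K^{-1/2}$ of the $K^2$ blocks is active. In an active block, the entries shared by exceptional rows and columns are raised by an amount of order $1/K$.

The sum of a row over the active blocks would reveal whether it is exceptional, but its sum over all blocks does not. An estimator must therefore find the active blocks. Monotonicity prevents us from centering the perturbation, so these blocks leak through low moments of the partial row and column sums. We cancel the leak by placing a very fine ordering on the ordinary rows and columns. After this, moments of three or fewer distinct entries carry no information about the active blocks, and larger patterns are too weak to be useful.
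\end{remark}

\begin{remark}[Tournaments]
A matrix of winning probabilities is \emph{strongly stochastically transitive} if the players can be ranked so that a better player has at least as large a chance against every opponent. Our hard kernels take values in $[1/2,3/4]$. Let the rows be $n$ strong players and the columns $n$ weak players. Let $i$ beat $j$ with probability $\theta_{ij}$, and let games within each side be fair. This tournament is strongly stochastically transitive. Averaging an estimator over the fair games increases neither its degree nor its error on the other games. Hence the bound $n^{1+c}$ also holds in the model of \cite{SBGW17}.
\end{remark}

\subsubsection{Smooth tables}

\begin{theorem}\label{thm:smooth}
For each $\alpha>0$ there is $c_\alpha>0$ such that, for all large $n$ and all $D\ge1$, every estimator $f$ of degree $D$ satisfies
\[
\sup_{Q\in\cS_\alpha}\E\|f(\bX)-\bth\|^2\ge c_\alpha D^{-24}\,n^{\gamma(\alpha)}.
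\]
For $\alpha\le1/3$ the bound holds for all estimators, without the factor $D^{-24}$.
\end{theorem}

Since $\|\hth-\bth\|^2\ge\frac12\|f-\bth\|^2-\|\hth-f\|^2$, Lemma \ref{lem:codes}$(a)$ turns both theorems into statements about codes.

\begin{corollary}
For large $n$, a plug-in code of degree $n^c$ on $\cM$ has worst-case overhead at least $n^{1+c}/3$. A plug-in code of degree $n^{o(1)}$ on $\cS_\alpha$ has worst-case overhead at least $n^{\gamma(\alpha)-o(1)}$.
\end{corollary}

\subsection{Practical latent-based compression}

\begin{theorem}\label{thm:alg}
For each $\alpha>0$, the code of Section \ref{sec:impl} runs in polynomial time and satisfies
\[
\sup_{Q\in\cS_\alpha}\Ov(Q)\le C\,n^{\gamma(\alpha)}\log n.
\]
\end{theorem}

\begin{example}
For Lipschitz kernels the ideal overhead is $O(n\log n)$. The efficient exponent is $4/3$, and the previous lower bound was $5/4$. For $\alpha=1/3$ the spectral exponent is $8/5$, while matching-based estimation attains the information-theoretic value $3/2$.
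\end{example}

\section{Discussion and extensions}\label{sec:disc}

We showed that, with continuous latents, low-degree methods lose a power of $n$ relative to the ideal overhead. This happens for monotone kernels, and for H\"older kernels exactly when $\alpha>1/3$. In the H\"older case we identified the power. Several questions remain.

\medskip\noindent\emph{The monotone exponent.} The low-degree lower bound is $1+c$ and the best algorithmic exponent is $7/6$. We made no attempt to optimize $c$.

\medskip\noindent\emph{Reductions.} It would be valuable to derive either lower bound from a standard hardness assumption, and to extend it beyond plug-in codes.

\medskip\noindent\emph{Rectangular tables.} When the numbers of rows and columns are different powers of $n$, one side is easier to cluster than the other. We expect additional regimes to appear in \eqref{eq:gamma}.

\appendix

\section{A basic fact}\label{app:fact}

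The joint cumulant of $Y_1,\dots,Y_t$ is
\begin{equation}\label{eq:cum}
\kappa(Y_1,\dots,Y_t)=\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\E\prod_{l\in B}Y_l,
\end{equation}
where $\pi$ ranges over the partitions of $[t]$. We have $\sum_\pi(|\pi|-1)!\le t^t$. For $t\ge2$, the cumulant does not change when constants are added to the variables. It vanishes if the variables split into two nonempty families across which all multilinear moments factorize.

The next lemma is a form of the bound of \cite{SW22} for binary observations. We include the proof.

\begin{lemma}\label{lem:SW}
Let $(\theta_e)$ be a finite family of random variables in $[1/4,3/4]$. Given this family, let the $X_e$ be independent Bernoulli$(\theta_e)$. Fix $e_0$, and for a set $H$ of indices put $\kappa_H:=\kappa(\theta_{e_0},(\theta_e)_{e\in H})$. Then every polynomial $f$ of degree at most $D$ satisfies
\[
\E(\theta_{e_0}-f(X))^2\ge\Var(\theta_{e_0})-\Sigma,\qquad \Sigma:=\sum_{1\le|H|\le D}16^{|H|}\kappa_H^2.
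\]
\end{lemma}

\begin{proof}
Put $\phi=\theta_{e_0}-\E\theta_{e_0}$. After shifting $f$, we must bound $\E(\phi-f)^2$, and we may take $f$ multilinear. Let the $\varepsilon_e$ be independent uniform signs. Generate $X_e$ as $(1+\varepsilon_e)/2$ with probability $1/2$, and as a Bernoulli$(2\theta_e-1/2)$ variable otherwise. Then $\E[X_e\mid\theta,\varepsilon]=\theta_e+\varepsilon_e/4$, so
\[
\E[f(X)\mid\varepsilon]=\sum_H4^{-|H|}\,\E[\partial_Hf(\theta)]\prod_{e\in H}\varepsilon_e.
\]
Jensen's inequality gives $\E f^2\ge\sum_H16^{-|H|}(\E\,\partial_Hf(\theta))^2$. The moment--cumulant formula, applied to each monomial, gives
\[
\E[\phi f(X)]=\E[\phi f(\theta)]=\sum_{1\le|H|\le D}\kappa_H\,\E\,\partial_Hf(\theta).
\]
By Cauchy--Schwarz, $\E[\phi f]\le(\Sigma\,\E f^2)^{1/2}$. Hence $\E(\phi-f)^2\ge\E\phi^2-\Sigma$.
\end{proof}

We apply the lemma with a random kernel. The resulting bound on the average error implies the same bound for some kernel. We write $H^+$ for the multiset formed by $e_0$ and the entries observed in $H$, and we view it as a bipartite multigraph on rows and columns. It has $t:=|H|+1$ edges, and we denote its number of vertices by $s$.

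\section{Proofs of results on ideal compression}

\subsection{Proof of Lemma \ref{lem:codes}}

$(a)$ Condition on the latents. Each header $y$, of length $\ell_y$, determines predictions $\hat\theta^y_e$ and a law $\sP_y$ on tables. Put
\[
a^y_e=\sqrt{\theta_e\hat\theta^y_e}+\sqrt{(1-\theta_e)(1-\hat\theta^y_e)},\qquad Z_y=\frac{(\sP_y(\bX)/\sP_{\bth}(\bX))^{1/2}}{\prod_ea^y_e}.
\]
Integrating the entries in reverse coding order gives $\E Z_y=1$. By Kraft's inequality, $\E\sum_y2^{-\ell_y}Z_y\le1$. Keep only the term of the header actually used, apply Jensen's inequality, and average over the latents:
\[
\E\sum_e-\log_2a_e\le\E\ell+\tfrac12\E\log_2\frac{\sP_{\bth}(\bX)}{\sP_y(\bX)}\le\tfrac12\big(\Red(Q)+\E\ell\big).
\]
Finally, $-\log_2a_e\ge1-a_e\ge(\theta_e-\hat\theta_e)^2/2$.

$(b)$ For a fixed clipped matrix $\bth'$,
\begin{equation}\label{eq:chi}
\E\Big[\frac{\sP_{\bth}(\bX)}{\sP_{\bth'}(\bX)}\Bigm|\bth\Big]=\prod_e\Big(1+\frac{(\theta_e-\theta'_e)^2}{\theta'_e(1-\theta'_e)}\Big)\le\exp\big(6\|\bth-\bth'\|^2\big).
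\end{equation}
Divide by the right side, sum over $\bth'\in\Theta$, keep the term $\hth$ and apply Jensen's inequality. This gives $\E\ln(\sP_{\bth}/\sP_{\hth})\le\ln|\Theta|+6\E\|\hth-\bth\|^2$. Arithmetic coding adds at most two bits. \qed

\subsection{Proof of Proposition \ref{prop:ideal}}

Let $\Theta$ be a set of clipped matrices that approximates every possible $\bth$ within squared distance $R$, and let $\hth$ maximize the likelihood over $\Theta$. Comparing $\hth$ with the element nearest to $\bth$ and using \eqref{eq:chi}, we get $\Ov\le C(1+\log|\Theta|+R)$.

The coordinatewise monotone functions from $[0,1]^2$ to $[0,1]$ have an $\varepsilon$-net in $L^2$ of log-cardinality at most $C\varepsilon^{-2}\log^2(1/\varepsilon)$ \cite{GW07}. Take $\varepsilon=n^{-1/2}$, average the net over the cells of the $n\times n$ grid, clip, and apply all row and column permutations. This gives $R=n$ and $\log|\Theta|\le Cn\log^2n$.

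For $\cS_\alpha$, describe the $2n$ latents and the Taylor polynomials of $Q$ on a $k\times k$ grid, with $O(\log n)$ bits per number. Then $R\le Cn^2k^{-2\alpha}$ and $\log|\Theta|\le C(k^2+n)\log n$. Take $k=\lceil n^{1/(1+\alpha)}\rceil$. \qed

\section{Proof of Theorem \ref{thm:mono}}

Let $A$ be a large absolute constant, and set
\begin{equation}\label{eq:par}
K=\lfloor n^{1/A}\rfloor,\quad b=\frac nK,\quad \rho=K^{-1/2},\quad\delta=\frac1{32K},\quad p=\Big(\frac{K^{31/20}}{b}\Big)^{1/2},\quad\eta=p^{3/10}.
\end{equation}
We write $\poly$ for a quantity bounded by $K^C$, with $C$ independent of $A$. Since $p\le K^{-A/3}$, we can choose $A$ so that each of the finitely many expressions $\poly\,p^{1/20}$ below tends to zero. Throughout, $n$ is large.

\subsection{An increasing chain with symmetric moments}

\begin{lemma}\label{lem:chain}
There are $N\le\poly$ and points $\bw_1,\dots,\bw_N\in[0,1]^{2K}$ with the following properties, where $\bw_{N+1}:=\bone$.
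\begin{enumerate}
\item[$(a)$] $\bw_{\tau+1}-\bw_\tau\ge1/(5N)$ in every coordinate, for all $\tau\in[N]$.
\item[$(b)$] For $\tau$ uniform on $[N]$, the moments of $\bw_\tau$ of order at most three are invariant under permutations of the coordinates.
\item[$(c)$] Let $q\in\{1,3\}$, $R\ge1$ and $\|\boldsymbol y\|_\infty\le R$. There are reals $\lambda_\tau$ with $\sum_{\tau\le N}|\lambda_\tau|\le\poly R^q$ such that $f(\boldsymbol y)=\sum_{\tau\le N}\lambda_\tau f(\bw_\tau)$ for every polynomial $f$ of degree at most $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda=\{\boldsymbol a_0,\dots,\boldsymbol a_{J-1}\}$ be the set of vectors in $\mathbb Z_{\ge0}^{2K}$ with coordinate sum at most three, and let $N=J^4$. Let $\sigma(\tau)$ be the sum, modulo $J$, of the four base-$J$ digits of $\tau-1$. Define
\[
\bw_\tau=\frac{4\tau\bone+\boldsymbol a_{\sigma(\tau)}}{5N}.
\]
The coordinates of the $\boldsymbol a_j$ lie in $[0,3]$, which gives $(a)$.

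For uniform $\tau$ the digits are independent and uniform. So $\sigma(\tau)$ is uniform and independent of any three of them. For $j\le3$, the power $\tau^j$ is a sum of monomials that each involve at most three digits. Hence $\E[\tau^jg(\boldsymbol a_{\sigma(\tau)})]=\E[\tau^j]\,\E[g(\boldsymbol a_{\sigma(\tau)})]$ for every function $g$. Since $\Lambda$ is permutation invariant, $(b)$ follows.

For $(c)$, put $g(\boldsymbol y)=f(\boldsymbol y/(5N))$. For each $\boldsymbol a\in\Lambda$, choose four indices $\tau$ with $\boldsymbol a_{\sigma(\tau)}=\boldsymbol a$. The polynomial $x\mapsto g(x\bone+\boldsymbol a)$ has degree at most three and equals $f(\bw_\tau)$ at $x=4\tau$. Lagrange interpolation at $x=0$ writes $g(\boldsymbol a)$ as a combination of these four values, with coefficients at most $N^3$ in absolute value. Newton's formula reads
\[
f(\boldsymbol y)=\sum_{\boldsymbol a\in\Lambda:\ \|\boldsymbol a\|_1\le q}\Delta^{\boldsymbol a}g(0)\prod_l\binom{5Ny_l}{a_l}.
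\]
Each forward difference $\Delta^{\boldsymbol a}g(0)$ is a combination of values of $g$ on $\Lambda$ with total weight at most $8$. Each product is at most $(7NR)^q$ in absolute value.
\end{proof}

\subsection{The kernel}

Index the $2K$ coordinates by pairs $(r,z)\in[K]\times\{0,1\}$, and let $\boldsymbol\zeta$ be the vector with $\zeta_{r,z}=z$. For a \emph{type} $\tau\in[N+1]$, define
\[
x(\tau)=\mathbf 1\{\tau=N+1\},\qquad F(\tau)=\eta\bw_\tau+x(\tau)\boldsymbol\zeta.
\]
Thus $F(N+1)=\eta\boldsymbol y$, where $\boldsymbol y=\bone+\boldsymbol\zeta/\eta$ and $\|\boldsymbol y\|_\infty\le2/\eta$. Let $\lambda_\tau$ and $\lambda'_\tau$ be the coefficients of Lemma \ref{lem:chain}$(c)$ for this $\boldsymbol y$, with $q=3$ and $q=1$ respectively. For $\tau\le N$, set
\[
\mu(\tau)=\frac1N-p\lambda_\tau,\qquad\chi(\tau)=\frac{p\lambda'_\tau}{\mu(\tau)},
\]
and set $\mu(N+1)=p$, $\chi(N+1)=0$.

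We have $\sum\lambda_\tau=1$ and $p\sum|\lambda_\tau|\le\poly\,p/\eta^3=\poly\,p^{1/10}$. So $\mu$ is a probability distribution, $\mu(\tau)\ge1/(2N)$ for $\tau\le N$, and $|\chi|\le\poly\,p/\eta$. By construction, for $\tau\sim\mu$,
\begin{align}
\E f(F(\tau))&=\frac1N\sum_{\tau'\le N}f(\eta\bw_{\tau'})&&\text{if }\deg f\le3,\label{eq:m3}\\
\E[\chi(\tau)f(F(\tau))]&=\E[x(\tau)f(F(\tau))]&&\text{if }\deg f\le1.\label{eq:m1}
\end{align}
In particular, $\E\chi=\E x=p$.

Divide $[0,1]$ into intervals labelled by $(r,\tau)\in[K]\times[N+1]$, in lexicographic order, where interval $(r,\tau)$ has length $\mu(\tau)/K$. Each row and column then has a uniform \emph{group} $r$ and an independent type $\tau\sim\mu$. A \emph{block} is a pair of a row group and a column group. Draw independent Bernoulli$(\rho)$ variables $\boldsymbol z=(z_{rr'})$, one for each block.

Consider a row with label $(r,\tau)$ and a column with label $(r',\tau')$. Write $z=z_{rr'}$, $x=x(\tau)$, $x'=x(\tau')$, and similarly $\chi,\chi'$. Define
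\begin{align}
Q&=\tfrac12+3\delta(r+r')+\delta G,\nonumber\\
G&=pF(\tau)_{r',z}+pF(\tau')_{r,z}+z\big\{(x-p)(x'-p)-(\chi-p)(\chi'-p)\big\}.\label{eq:G}
\end{align}

\begin{lemma}\label{lem:monotone}
For every $\boldsymbol z$, the kernel $Q$ belongs to $\cM$ and takes values in $[1/2,3/4]$. Moreover,
\begin{equation}\label{eq:spike}
|G-zxx'|\le3p\eta.
\end{equation}
\end{lemma}

\begin{proof}
Expanding \eqref{eq:G} gives
\[
G=zxx'+p\eta(\bw_\tau)_{r',z}+p\eta(\bw_{\tau'})_{r,z}+z(p\chi+p\chi'-\chi\chi').
\]
The last term is at most $\poly\,p^2/\eta^2=\poly\,p^{1/10}\,p\eta\le p\eta/(10N)$ in absolute value. This proves \eqref{eq:spike}.

When $\tau$ increases by one, the first term does not decrease, and the second increases by at least $p\eta/(5N)$. So $G$ is nondecreasing in $\tau$, and likewise in $\tau'$. Since $G\in[-1,2]$, the term $3\delta(r+r')$ gives monotonicity across groups. The range follows from $\delta=1/(32K)$.
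\end{proof}

From now on we condition on the groups of all rows and columns. We assume that each group has at most $2b$ members, which holds with probability at least $1/2$. The remaining random variables, namely the types and the $z_{rr'}$, are mutually independent.

\begin{lemma}\label{lem:three}
If $B$ is a set of at most three distinct entries, then $\E[\prod_{e\in B}\theta_e\mid\boldsymbol z]$ does not depend on $\boldsymbol z$.
\end{lemma}

\begin{proof}
By \eqref{eq:m3} and Lemma \ref{lem:chain}$(b)$, the moments of $F$ up to order three are invariant under exchanging the coordinates $(r,0)$ and $(r,1)$, for any $r$. The term in braces in \eqref{eq:G} has mean zero when either type is integrated out. So $\E[G_e\mid\boldsymbol z]$ is constant, and it suffices to treat the centered variables $\bar G_e$. Let $\bar F$ be the centered version of $F$. Moments factorize over the connected components of $B$, so we may assume that $B$ is a star or a path with three edges.

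Suppose that $B$ is a star, centered at a row with label $(r,\tau)$. Integrating out the type of a leaf in group $r'$ replaces $\bar G_e$ by $p\bar F(\tau)_{r',z_{rr'}}$. We are left with a moment of $F$ of order at most three, which does not depend on $\boldsymbol z$. Stars centered at a column are symmetric.

Suppose that $B$ is a path whose middle edge $e$ has endpoint types $\tau,\tau'$. Integrating out the two leaves gives $p^2\,\E[\phi(\tau)\bar G_e\phi'(\tau')]$, where $\phi$ and $\phi'$ are coordinates of $\bar F$. The first two terms of \eqref{eq:G} contribute zero, because each is independent of one centered factor. The third term contributes a multiple of
\[
\E[\phi x]\,\E[\phi'x]-\E[\phi\chi]\,\E[\phi'\chi],
\]
which vanishes by \eqref{eq:m1}.
\end{proof}

\subsection{Bounding the cumulants}

Suppose that we observe $T\ge1$ conditionally independent tables. In Lemma \ref{lem:SW}, an index is then an entry together with a copy number. Fix a target entry $e_0$. Suppose that $H^+$ has $t$ edges and $s$ vertices, and meets $g$ groups and $\omega$ blocks. Row groups and column groups are counted separately.

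\begin{lemma}\label{lem:cumbound}
If $\kappa_H\ne0$, then $\omega\ge g-1$, $s\le5t/4+1$, and
\[
|\kappa_H|\le(2t)^t\,\delta^tp^s\rho^\omega\cdot\frac{3\eta}{\rho p}.
\]
\end{lemma}

\begin{proof}
Consider the graph whose vertices are the $g$ groups and whose edges are the $\omega$ blocks. If it were disconnected, the entries would split into two independent families and $\kappa_H$ would vanish. Hence $\omega\ge g-1$.

For a connected component $\Gamma$ of $H^+$, let $t_\Gamma$ and $s_\Gamma$ count its edges and vertices, so that $s_\Gamma\le t_\Gamma+1$. Let $\Gamma_0$ be the component containing $e_0$. Suppose that some $\Gamma\neq\Gamma_0$ has at most three edges, none repeated. Given $\boldsymbol z$, its entries are independent of the other entries, and their multilinear moments are constant by Lemma \ref{lem:three}. The unconditional multilinear moments then factorize, and $\kappa_H=0$. Therefore
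\begin{equation}\label{eq:comp}
\text{every }\Gamma\ne\Gamma_0\text{ has }t_\Gamma\ge4\text{ or }s_\Gamma\le t_\Gamma.
\end{equation}
In both cases $s_\Gamma\le5t_\Gamma/4$. Summing over the components gives $s\le5t/4+1$.

We have $\kappa_H=\delta^t\kappa((G_e)_{e\in H^+})$. By \eqref{eq:spike}, every partition $\pi$ of the edges satisfies
\begin{equation}\label{eq:expand}
\prod_{B\in\pi}\E\prod_{e\in B}|G_e|\le\sum_{S\subseteq H^+}\rho^{\omega(S)}p^{s(S)}(3p\eta)^{t-|S|},
\end{equation}
where $\omega(S)$ and $s(S)$ count the blocks and vertices met by $S$. Indeed, each such block contributes at least one factor $\rho$, and each such vertex at least one factor $p$.

Fix $S$ and a component $\Gamma$, and let $m=|\Gamma\setminus S|$. We claim that
\[
p^{s(S\cap\Gamma)}(3p\eta)^m\le p^{s_\Gamma}\rho^m,
\]
with an additional factor $3\eta/(\rho p)\ge1$ on the right when $\Gamma=\Gamma_0$. If $s_\Gamma\le s(S\cap\Gamma)+m$, this follows from $3\eta\le\rho$. By connectivity, the only other possibility is that $S\cap\Gamma=\emptyset$ and $s_\Gamma=m+1$. The left side is then $p^{s_\Gamma}(3\eta)^m/p$. If $\Gamma\ne\Gamma_0$, then $m\ge4$ by \eqref{eq:comp}, and
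\[
(3\eta)^m/p\le(3\eta p^{-1/4})^m=(3p^{1/20})^m\le\rho^m.
\]
If $\Gamma=\Gamma_0$, then $m\ge1$ and $(3\eta)^m/p\le\rho^m\cdot3\eta/(\rho p)$. This proves the claim.

Since $\omega(S)+t-|S|\ge\omega$, each of the $2^t$ terms in \eqref{eq:expand} is at most $p^s\rho^\omega\cdot3\eta/(\rho p)$. We conclude by \eqref{eq:cum}.
\end{proof}

\subsection{Conclusion of the proof}

Assume $D,T\le K^{1/200}$. To specify $H$ with given $t,s,g$, we choose the $g-2$ groups and the $s-2$ vertices not determined by $e_0$, and then the edges and their copy numbers. Since $g\le s\le2t$, the number of choices is at most
\[
(2K)^{g-2}(2bg)^{s-2}(s^2T)^{t-1}\le K^{g-2}\,b^{s-2}\,(4t)^{4t}\,T^t.
\]
By Lemma \ref{lem:cumbound} and \eqref{eq:par}, whenever $\kappa_H\ne0$ we have
\[
K^{g-2}\rho^{2\omega}\le1,\qquad\delta^{2t}(bp^2)^s\le K^{-2t+\frac{31}{20}(\frac{5t}4+1)}\le K^{2-t/16}.
\]
Summing over $s$, $g$ and $t$, we obtain
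\[
\Sigma\le\frac{9\eta^2K^2}{\rho^2p^2b^2}\sum_{t=2}^{D+1}\big((Ct)^6\,T\,K^{-1/16}\big)^t\le\frac{9\eta^2K^2}{\rho^2p^2b^2}.
\]
The last step holds because $(Ct)^6T\le C'K^{7/200}$ and $7/200<1/16$.

On the other hand, $zxx'$ is Bernoulli$(\rho p^2)$ and $\eta^2/\rho\to0$. So \eqref{eq:spike} gives $\Var(\theta_{e_0})\ge\delta^2\rho p^2/2$, and
\[
\frac{\Sigma}{\Var(\theta_{e_0})}\le\frac{18\,\eta^2K^2}{\rho^3\delta^2(bp^2)^2}\le\poly\,\eta^2\to0.
\]
By Lemma \ref{lem:SW}, the conditional mean squared error on each entry is at least $\delta^2\rho p^2/4$. Summing over the entries and removing the conditioning,
\[
\E\|f-\bth\|^2\ge\frac{n^2\delta^2\rho p^2}{8}=\frac{nK^{1/20}}{8192}.
\]
The theorem follows with $c=1/(400A)$. \qed

\section{Proof of Theorem \ref{thm:smooth}}

Fix a nonzero $C^\infty$ function $\psi$, supported inside $(0,1)$, with $|\psi|\le1$ and $\psi(1-x)=-\psi(x)$. Divide $[0,1]$ into $k$ equal cells. Let $a(u)$ be the cell of $u$, and put $\beta(u)=\psi(ku-a(u)+1)$. With independent uniform signs $(\xi_{aa'})$, define
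\[
Q(u,v)=\tfrac12+\delta\,\xi_{a(u)a(v)}\,\beta(u)\beta(v).
\]
Then $Q\in\cS_\alpha$ if $\delta\le k^{-\alpha}/C$, and $\Var(\theta_e)\ge\delta^2/C$. For uniform $u$, the variable $\beta(u)$ is symmetric and independent of $a(u)$.

\subsection{The low-degree bound}

We claim that $\kappa_H=0$ unless $s\le t$, and that
\begin{equation}\label{eq:smoothcum}
|\kappa_H|\le t^{3t}\,\delta^t\,k^{-(s-t/2-1)}.
\end{equation}
Changing the sign of $\beta$ at one vertex preserves the law of the model, and changes the sign of $\theta_e-1/2$ on all edges at that vertex. So $\kappa_H=0$ unless all degrees in $H^+$ are even, in which case $s\le t$.

By the law of total cumulance \cite{Bri69},
\[
\kappa_H=\sum_\pi\kappa\big((g_B)_{B\in\pi}\big),\qquad g_B:=\kappa\big((\theta_e-\tfrac12)_{e\in B}\mid\boldsymbol u,\boldsymbol v\big),
\]
where $\pi$ ranges over the partitions of the edges of $H^+$. Let $E_B$ be the event that the rows of $B$ share a cell and the columns of $B$ share a cell. Since the signs are independent and symmetric, $g_B=0$ unless $|B|$ is even and $E_B$ holds. Also $|g_B|\le(\delta|B|)^{|B|}$, and $g_B$ depends only on the latents of the vertices of $B$. Hence a partition contributes only if its parts have even size and are connected through shared vertices.

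For such a partition, merge the rows of each part, and merge the columns of each part. The result is a connected graph with at most $t/2$ distinct edges, and therefore at most $t/2+1$ vertices. So the events $E_B$ together impose at least $s-t/2-1$ independent equalities between cells. A set of equalities of rank $j$ has probability $k^{-j}$, and rank is subadditive. Thus every product of expectations in the expansion \eqref{eq:cum} of $\kappa((g_B))$ is at most $(\delta t)^tk^{-(s-t/2-1)}$ in absolute value. There are at most $t^t$ partitions $\pi$, and \eqref{eq:smoothcum} follows.

There are at most $(2n)^{s-2}t^{2t}$ sets $H$ with given $t$ and $s\le t$. If $k^2\le n$, the quantity $n^sk^{-2s}$ is largest at $s=t$. Therefore
\[
\Sigma\le\sum_{t=2}^{D+1}(Ct)^{8t}\,\delta^{2t}(n/k)^{t-2}=\delta^4\sum_{t=2}^{D+1}(Ct)^{8t}\Big(\frac{n\delta^2}k\Big)^{t-2}.
\]
Choose
\[
k=\big\lfloor\min\{n^{1/(2\alpha+1)},n^{1/2}\}\big\rfloor,\qquad\delta^2=(C_1D)^{-24}\,\frac kn,
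\]
with $C_1=C_1(\alpha)$ large. Then $\delta\le k^{-\alpha}/C$, because $k^{2\alpha+1}\le n$. Since $8t\le24(t-2)$ for $t\ge3$, we get $\Sigma\le C\delta^4=o(\Var(\theta_{e_0}))$. By Lemma \ref{lem:SW}, the total error is at least $n^2\delta^2/C\ge c_\alpha D^{-24}nk$. For $\alpha\ge1/3$, the product $nk$ has order $n^{\gamma(\alpha)}$.

\subsection{The case $\alpha\le1/3$}

This is the usual minimax argument, cf.\ \cite{GLZ15}. Take $k=\lceil n^{1/(1+\alpha)}\rceil$ and $\delta=c_0k^{-\alpha}$, with $c_0$ small. Reveal the latents. With probability tending to one, each cell contains at most $2n/k$ rows and $2n/k$ columns. Each sign $\xi_{aa'}$ affects only its own block. The Kullback--Leibler divergence between the two laws of that block is at most $C\delta^2n^2/k^2\le Cc_0^2$. Hence the expected posterior variance of each sign is at least $1/2$. Every estimator then has error at least $n^2\delta^2/C\ge c_\alpha n^{2/(1+\alpha)}$. \qed

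\section{Proofs for latent-based encoders}\label{app:alg}

We prove Theorem \ref{thm:alg}. Put $\boldsymbol W=\bX-\bth$. Clipping does not increase the error, and rounding adds $O(1)$ to it. By Lemma \ref{lem:codes}$(b)$, it suffices to bound the header length and $\E\|\hth-\bth\|^2$ by $Cn^{\gamma(\alpha)}\log n$.

\subsection{Spectral estimation}

This case is essentially in \cite{Xu18}. Expand $Q$ in its first argument on each of $k$ equal cells. This gives a matrix $\bth_0$ of rank at most $\lceil\alpha\rceil k$ with $\|\bth_0-\bth\|^2\le Cn^2k^{-2\alpha}$. From $\|\bX-\hth\|\le\|\bX-\bth_0\|$ we get
\[
\|\hth-\bth\|^2\le\|\bth_0-\bth\|^2+C\sqrt k\,\|\boldsymbol W\|_{\rm op}\,\|\hth-\bth_0\|.
\]
Since $\E\|\boldsymbol W\|_{\rm op}^2\le Cn$, it follows that $\E\|\hth-\bth\|^2\le C(n^2k^{-2\alpha}+nk)\le Cn^{\gamma(\alpha)}$. The header has $O(nk\log n)$ bits.

\subsection{Matching-based estimation}

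Fix a quadrant $I\times J$, and define
\[
g_{ii'}=\int_0^1Q(u_i,v)Q(u_{i'},v)\,{\rm d}v,\qquad d_{ii'}=g_{ii}+g_{i'i'}-2g_{ii'},\qquad\varepsilon=C\sqrt{\frac{\log n}n}.
\]
By Hoeffding's and Chernoff's inequalities, the following hold with probability at least $1-n^{-2}$. For all distinct $i,i'\in I$,
\[
\Big|\frac1{|J^c|}\sum_{j\notin J}X_{ij}X_{i'j}-g_{ii'}\Big|\le\varepsilon,\qquad\Big|\frac1{|J|}\sum_{j\in J}(\theta_{ij}-\theta_{i'j})^2-d_{ii'}\Big|\le\varepsilon.
\]
In addition, each of the $k$ equal cells of $[0,1]$ contains at least $h+1$ of the latents $(u_i)_{i\in I}$.

On this event, let $S^\circ$ be the matrix that averages over the other rows in the same cell. It is feasible in \eqref{eq:LP}, and $\sum S^\circ_{ii'}d_{ii'}\le nk^{-2\alpha}$. Every doubly stochastic $S$ satisfies
\[
\sum_{i,i'}S_{ii'}d_{ii'}=2\sum_ig_{ii}-2\sum_{i,i'}S_{ii'}g_{ii'}.
\]
Hence the maximizer of \eqref{eq:LP} has $\sum S_{ii'}d_{ii'}\le n(k^{-2\alpha}+4\varepsilon)$. By Jensen's inequality,
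\[
\|S\bth_{IJ}-\bth_{IJ}\|^2\le n^2(k^{-2\alpha}+5\varepsilon).
\]
The same argument applies to $S'$. Since $\|S\|_{\rm op}\le1$, and the complementary event contributes $O(1)$,
\[
\E\|S\bth_{IJ}S'^{\sf T}-\bth_{IJ}\|^2\le Cn^2(k^{-2\alpha}+\varepsilon).
\]
Given the latents, $\boldsymbol W_{IJ}$ has independent centered entries and is independent of $(S,S')$. So
\[
\E\|S\boldsymbol W_{IJ}S'^{\sf T}\|^2\le\E\big[\|S\|^2\|S'\|^2\big]\le(n/h)^2\le Ck^2.
\]
Summing over the quadrants gives $\E\|\tth-\bth\|^2\le CR$, where $R:=n^{2/(1+\alpha)}+n^{3/2}\sqrt{\log n}$.

Finally, $\bth$ is within squared distance $Cn^2k^{-2\alpha}\le CR$ of a matrix $\bth_0$ with at most $k$ distinct rows and $k$ distinct columns. Let $\Pi$ and $\Pi'$ be the averaging projections of the two $k$-means partitions, so that $\hth=\Pi\tth\Pi'$. The approximation guarantee gives
\[
\|\hth-\tth\|\le\|\Pi\tth-\tth\|+\|\tth\Pi'-\tth\|\le C\|\tth-\bth_0\|.
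\]
Hence $\E\|\hth-\bth\|^2\le CR$. The header has $O((n+k^2)\log n)$ bits. Both quantities are $O(n^{\gamma(\alpha)}\log n)$. Linear programming, approximate $k$-means and the singular value decomposition all run in polynomial time. \qed

\end{document}
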